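# Goldbach's problem with Beatty primes: an exceptional set below the square root

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every irrational $\alpha\in(1,2)$ and every real $\beta$, all but $O(X^{2/5+\varepsilon})$ even integers up to $X$ are sums of two primes of the form $\lfloor\alpha m+\beta\rfloor$. No Diophantine condition on $\alpha$ is needed. The exponent is new even for unrestricted primes, where the best known exponent was $1/2$, also under the generalized Riemann hypothesis. The proof uses the recently established zero-free half-plane $\Re s>7/8$ for Dirichlet $L$-functions.

## 1. Introduction

For $\alpha>1$ and $\beta\in\mathbb R$, let $\mathcal B_{\alpha,\beta}=\{\lfloor\alpha m+\beta\rfloor:m\in\mathbb Z\}\cap\mathbb N$.

**Previous results.** Banks, Güloğlu and Nevans [1] considered irrational $\alpha$ of finite type. For $\alpha<2$ they showed that all but $O_C(X(\log X)^{-C})$ even $N\le X$ are sums of two primes from $\mathcal B_{\alpha,\beta}$. For $\kappa\ge3$ and $\alpha<\kappa$ they showed that every large $N\equiv\kappa\pmod 2$ is a sum of $\kappa$ such primes. Kumchev [12] and Vaughan [22] studied primes from several Beatty sequences. For two sequences such that the pair $(1/\alpha_1,1/\alpha_2)$ is of finite type, Kumchev obtained $O(X^{1-c})$ exceptions, with an unspecified $c=c(\alpha_1,\alpha_2)>0$.

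Each of these binary exceptional sets has at least $E(X)$ elements, where $E(X)$ counts the even $N\le X$ that are not sums of two primes. Montgomery and Vaughan [16] proved $E(X)\ll X^{1-c}$. Pintz [18] obtained the exponent $0.72$, and Zhao [23] obtained $0.7$. Using the zero-free half-plane of [17], Pintz and Althöfer [19] obtained $7/12+\varepsilon$, and Li and Liu [13] proved
$$E(X)\ll X^{1/2}(\log X)^{100}.$$
Under the generalized Riemann hypothesis (GRH), Hardy and Littlewood [6] obtained the exponent $1/2+\varepsilon$ in 1924, and Goldston [5] proved $E(X)\ll X^{1/2}(\log X)^3$.

**New results.**

**Theorem 1.** *Let $\alpha>1$ be irrational, let $\beta\in\mathbb R$, and let $\varepsilon>0$.*

*(i) If $\alpha<2$, then all but $O_{\alpha,\varepsilon}(X^{2/5+\varepsilon})$ even $N\le X$ are sums of two primes from $\mathcal B_{\alpha,\beta}$.*

*(ii) If $\kappa\ge3$ and $\alpha<\kappa$, then every sufficiently large $N\equiv\kappa\pmod2$ is a sum of $\kappa$ primes from $\mathcal B_{\alpha,\beta}$, of which $\kappa-2$ are at most $N^{2/5+\varepsilon}$.*

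*(iii) If $\alpha_1,\alpha_2>1$ and $1,1/\alpha_1,1/\alpha_2$ are linearly independent over $\mathbb Q$, then for any $\beta_1,\beta_2$, all but $O_{\alpha_1,\alpha_2,\varepsilon}(X^{2/5+\varepsilon})$ even $N\le X$ have the form $p_1+p_2$ with primes $p_i\in\mathcal B_{\alpha_i,\beta_i}$.*

The conditions $\alpha<2$ and $\alpha<\kappa$ are necessary, by the argument of [1, §6], which does not use the type of $\alpha$. We deduce Theorem 1 from the following result, in which
$$\mathfrak S(N)=\prod_{p\mid N}\Big(1+\frac1{p-1}\Big)\prod_{p\nmid N}\Big(1-\frac1{(p-1)^2}\Big),\qquad \mathbb T=\mathbb R/\mathbb Z .$$

**Theorem 2.** *Let $\boldsymbol\gamma\in\mathbb R^d$ with $1,\gamma_1,\dots,\gamma_d$ linearly independent over $\mathbb Q$, and let $\mathcal U\subset\mathbb T^d$ be open and nonempty. For all but $O_{\boldsymbol\gamma,\mathcal U,\varepsilon}(X^{2/5+\varepsilon})$ even $N\le X$,*
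$$\#\{(p_1,p_2):p_1+p_2=N,\ p_1\boldsymbol\gamma\in\mathcal U\}\gg_{\mathcal U}\frac{\mathfrak S(N)N}{(\log N)^2}.$$
*In particular, $E(X)\ll_\varepsilon X^{2/5+\varepsilon}$.*

This lower bound has the right order of magnitude. We do not obtain an asymptotic formula.

Our only non-classical input is Theorem A below. It comes from a 2026 preprint accompanied by a Lean formalization, and it is also the input behind [13] and [19]. A reader who prefers not to rely on it may read our theorems as conditional on it. The exponent $2/5$ is new even under GRH.

**Method.** The usual approach bounds a fourth moment on the minor arcs. We show instead that the exponential sum of a suitable minorant for the primes has little $L^2$ mass on *every* subset of the minor arcs of measure $X^{-2/5-\varepsilon}$. Its large values are then harmless for every $N$, and Bessel's inequality is needed only for the remaining values. This property is required of only one of the two summands, so the Beatty conditions can be placed on the other.

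The main new estimate is Proposition 3. Its first step, a classification of pairs of frequencies by the geometry of numbers, follows an idea of Maynard [15, §9]. The resulting Type I and Type II ranges are those of Harman [7]. We build the minorant in the style of Ford and Maynard [3].

## 2. Notation and quoted results

Throughout, $X$ is large and
$$L=\log X,\qquad z=(2X)^{1/10},\qquad K=X^{3/5},\qquad P=X^{5/16},\qquad T_0=X^{1/1000}.$$
We write $F\lesssim G$ if $F\ll_\delta X^\delta G$ for every $\delta>0$, and we use the divisor bound freely. Put $e(x)=e^{2\pi ix}$ and $\widehat f(\theta)=\sum_nf(n)e(n\theta)$. Ramanujan's sum is $c_r(n)$, so $|c_r(n)|\le(r,n)$. A star restricts a sum to reduced residues or to primitive characters. A *dyadic* number is one of $1,2,4,\dots$.

Let $\nu$ be $X$ times Lebesgue measure on $\mathbb T$. Put
$$C(r,T)=\bigcup_{(a,r)=1}\{\theta\in\mathbb T:\|\theta-a/r\|\le T/X\}.$$
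For dyadic $T$ we call $C(r,T)$ a *block* of *weight* $rT$. The major arcs are $\mathfrak M=\bigcup_{r\le P}C(r,T_0)$, a disjoint union of arcs. The minor arcs are $\mathfrak m=\mathbb T\setminus\mathfrak M$.

**Theorem A** ([17, Theorem 1.1]). *No Dirichlet $L$-function has a zero with $\Re s>7/8$.*

Let $N(\sigma,T,\chi)$ count the zeros of $L(s,\chi)$ with $\Re s\ge\sigma$ and $|\Im s|\le T$.

**Theorem B** (Huxley [10], Jutila [11]; see also Heath-Brown [8]). *Put $B=12/5$ for $1/2\le\sigma<4/5$, and $B=2$ for $4/5\le\sigma\le1$. For $q,Q,T\ge1$ and $\delta>0$,*
$$\sum_{\chi\bmod q}N(\sigma,T,\chi)\ll_\delta(qT)^{B(1-\sigma)+\delta},\qquad \sum_{q\le Q}\ \sideset{}{^*}\sum_{\chi\bmod q}N(\sigma,T,\chi)\ll_\delta(QT)^{2B(1-\sigma)+\delta}.$$

Theorem A gives a power saving in the Bombieri–Vinogradov theorem:
$$\sum_{q\le X^{1/3}}\max_{y\le3X}\max_{(a,q)=1}\Big|\psi(y;q,a)-\frac y{\varphi(q)}\Big|\lesssim X^{15/16}.\tag{2.1}$$
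Indeed, in the proof in [2, Ch. 28], conductors of size $Q$ contribute $\lesssim X/Q+X^{5/6}+X^{1/2}Q$. By Theorem A and the explicit formula they also contribute $\lesssim QX^{7/8}$. Use the second bound when $Q\le X^{1/16}$ and the first otherwise.

If $|\theta-b/s|\le s^{-2}$, $(b,s)=1$ and $s,H\le X$, then [21, Lemma 2.2] gives
$$\sum_{h\le H}\min\Big(\frac Xh,\frac1{\|h\theta\|}\Big)\lesssim\frac Xs+H+s.\tag{2.2}$$

We use two standard sieve bounds. An interval of length $H\ge X^{1/2}$ contains $O(H/L)$ integers with no prime factor below $z$. An even $N$ has $O(\mathfrak S(N)N/\log^2N)$ representations as a sum of two primes.

Finally, we use Blichfeldt's bound. If the points of a lattice $\Gamma$ in a symmetric convex body $\mathcal K\subset\mathbb R^j$ span $\mathbb R^j$, then their number is $O_j(\operatorname{vol}\mathcal K/\det\Gamma)$.

## 3. Bilinear sums on small sets

A *Type II function* is a function
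$$f(n)=\sum_{\substack{mk=n\\ m\le4X/Y,\ k\le Y}}a_mb_k,\qquad |a_m|,|b_k|\le1,\qquad X^{3/10}\le Y\le6X^{2/5}.$$

**Proposition 3.** *Fix $\varepsilon\in(0,1/10]$. Let $A\subset\mathbb T$ be measurable, and suppose that $\nu(A)\le X^{3/5-\varepsilon}$ and*
$$\nu(A\cap C(r,T))\le X^{-\varepsilon}rT\quad\text{for every block of weight at most }K.\tag{3.1}$$
*Then $\int_A|\widehat f(\theta)|^2d\theta\lesssim X^{1-\varepsilon/2}$ for every Type II function $f$.*

For $U\ge1$ define
$$W_U(\theta,\theta')=\#\{1\le k,k'\le U:\|k\theta-k'\theta'\|\le U/X\}.$$

**Lemma 4.** *With $Y$ as above and $U,T$ running over dyadic numbers,*
$$W_Y(\theta,\theta')\ll\frac{Y^2}K+\sum_{U\le2Y}\frac YU\,1_{W_U(\theta,\theta')\ge1}+Y^2\sum_{T\le K}\ \sum_{r,r'\le K/T}\frac{1_{C(r,T)}(\theta)1_{C(r',T)}(\theta')}{[r,r']\,T}.$$

*Proof.* Assume $W_Y\ge1$ and regard $\theta,\theta'$ as real numbers. Then $W_Y$ counts the integer points with $x,x'\ge1$ in
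$$\mathcal K=\{(x,x',y):|x|,|x'|\le Y,\ |x\theta-x'\theta'-y|\le Y/X\}.$$
We distinguish cases by the dimension of the span of $\mathcal K\cap\mathbb Z^3$.

*Dimension 3.* Blichfeldt's bound gives $W_Y\ll Y^3/X\ll Y^2/K$.

*Dimension 1.* The points counted are $v,2v,\dots,Jv$ for some integer vector $v$, where $J=W_Y\le Y$. Since $Jv\in\mathcal K$, we have $W_U\ge1$ for the dyadic $U\in[Y/J,2Y/J)$. Also $J\le2Y/U$.

*Dimension 2.* The span is a plane $ax-a'x'=qy$ with $\gcd(a,a',q)=1$ and $q\ge0$.

Suppose $q=0$, and take independent $v_1,v_2\in\mathcal K\cap\mathbb Z^3$. Their projections to the first two coordinates are nonzero and proportional. Hence $j_1v_1+j_2v_2=(0,0,y)$ for some integers $0<|j_i|\le Y$. Then $|y|\le2Y^2/X<1$, so $y=0$, a contradiction.

Thus $q\ge1$. The integer points of the plane project bijectively onto the lattice $\{(x,x'):ax\equiv a'x'\bmod q\}$, which has determinant $q$. Put $\eta=\theta-a/q$ and $\eta'=\theta'-a'/q$. Let $T$ be the least dyadic number with $|\eta|,|\eta'|\le T/X$. The section of $\mathcal K$ by the plane projects onto
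$$\{(x,x'):|x|,|x'|\le Y,\ |x\eta-x'\eta'|\le Y/X\},$$
which has area $O(Y^2/T)$. So $W_Y\ll Y^2/(qT)$.

If $qT>K$, this is $O(Y^2/K)$. Otherwise let $r,r'$ be the reduced denominators of $a/q,a'/q$. Then $q=[r,r']$, $\theta\in C(r,T)$ and $\theta'\in C(r',T)$. ∎

**Lemma 5.** *If $A$ is as in Proposition 3, then*
$$\iint_{A\times A}W_Y\,d\nu\,d\nu\lesssim X^{-\varepsilon/2}Y^2\nu(A).$$

*Proof.* Put $R=\nu(A)$. We integrate the three terms of Lemma 4. The first gives $Y^2R^2/K\le X^{-\varepsilon}Y^2R$.

*The second term.* Let $U\le2Y$, $H=\lfloor X/(4U)\rfloor$ and $G(n)=\int_Ae(n\theta)\,d\nu$. By Parseval, $\sum_n|G(n)|^2=XR$. The Fejér kernel $\sum_{|m|<H}(1-|m|/H)e(mx)$ is nonnegative, and it is $\gg H$ for $\|x\|\le U/X$. Therefore
$$\iint_{A\times A}W_U\,d\nu\,d\nu\ll\frac1H\sum_{|m|<H}\Big|\sum_{k\le U}G(mk)\Big|^2\lesssim\frac{U^2R^2}H+\frac UH\sum_n|G(n)|^2\ll U^2R.$$
Here we separated $m=0$, applied Cauchy–Schwarz and the divisor bound to the other terms, and used $UR\ll X$. So each $U$ contributes
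$$\lesssim\frac YU\min(R^2,U^2R)\le YR^{3/2}\le X^{-\varepsilon/2}Y^2R.$$

*The third term.* Fix $T$ and put $x_r=\nu(A\cap C(r,T))$ for $r\le K/T$. Since $2x_rx_{r'}\le x_r^2+x_{r'}^2$,
$$\sum_{r,r'}\frac{x_rx_{r'}}{[r,r']T}\le\sum_r\frac{x_r^2}{rT}\sum_{r'\le K}\frac{(r,r')}{r'}\lesssim\sum_r\frac{x_r^2}{rT}.$$
Restrict $r$ further to a dyadic range $[Q,2Q)$, with $QT\le K$, and put $Z=\sum_rx_r^2$. It suffices to prove $Z/(QT)\ll X^{-\varepsilon/2}R$.

Distinct reduced fractions with denominators below $2Q$ are $(2Q)^{-2}$-separated. Hence
$$\sum_rx_r\ll(1+Q^2T/X)R\ll X^{1/5}R.\tag{3.2}$$
For $r\ne r'$ in our range we also have
$$\nu(C(r,T)\cap C(r',T))\ll(QT)^2/X.\tag{3.3}$$
To see this, note that $(a,a')\mapsto a/r-a'/r'$ maps $\mathbb Z/r\times\mathbb Z/r'$ onto $[r,r']^{-1}\mathbb Z/\mathbb Z$ with fibres of size $(r,r')$. It does not vanish on pairs of reduced residues. So at most $4Trr'/X$ pairs of arcs meet, and each intersection has $\nu$-measure at most $2T$.

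Now $Z=\int_A\sum_rx_r1_{C(r,T)}\,d\nu$. Cauchy–Schwarz and (3.1)–(3.3) give
$$Z^2\ll R\Big(\sum_rx_r^3+\frac{(QT)^2}X\Big(\sum_rx_r\Big)^2\Big)\ll X^{-\varepsilon}RQT\,Z+X^{-3/5}(QT)^2R^3.$$
Thus $Z/(QT)\ll X^{-\varepsilon}R+X^{-3/10}R^{3/2}\ll X^{-\varepsilon/2}R$. ∎

*Proof of Proposition 3.* Put $M=4X/Y$ and $\Phi(x)=(\sin(\pi x/2)/(\pi x/2))^2$. Then $\Phi\gg1$ on $[-1,1]$, and Poisson summation gives
$$\sum_{m\in\mathbb Z}\Phi(m/M)e(mx)\ll M\,1_{\|x\|\le1/M}.$$
Write $|\widehat f|=u\widehat f$ with $|u|=1$. By Cauchy–Schwarz in $m$ and Lemma 5,
$$\begin{aligned}\Big(\int_A|\widehat f|\,d\theta\Big)^2&\ll M\sum_{m\in\mathbb Z}\Phi(m/M)\Big|\sum_{k\le Y}b_k\int_Au(\theta)e(mk\theta)\,d\theta\Big|^2\\&\ll\frac{M^2}{X^2}\iint_{A\times A}W_Y\,d\nu\,d\nu\lesssim X^{1-\varepsilon/2}\operatorname{meas}(A).\end{aligned}$$
The hypotheses pass to subsets of $A$. Applying the last bound to $A_V=\{\theta\in A:V<|\widehat f(\theta)|\le2V\}$ gives $V^2\operatorname{meas}(A_V)\lesssim X^{1-\varepsilon/2}$. Sum over dyadic $V\le4X$. The set where $|\widehat f|\le1$ contributes at most $1$. ∎

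## 4. A minorant for the primes

Let $\mathcal R$ be the set of $n\in(X,2X]$ with no prime factor below $z$. Let $\mathcal N$ be the set of squarefree $n\in\mathcal R$ with no divisor in $[n^{3/10},n^{2/5}]$. Put $\lambda_1=1$. For distinct primes $p,p'\ge z$ put
$$\lambda_p=-1\ \ (p\le X^{1/3}),\qquad\lambda_p=-\tfrac12\ \ (X^{1/3}<p\le X^{2/3}),\qquad\lambda_{pp'}=\tfrac12\ \ (X^{1/3}<pp'\le X^{2/3}).$$
All other $\lambda_d$ are zero. Define
$$J(n)=\sum_{d\mid n}\lambda_d,\qquad\rho(n)=1_{\mathcal N}(n)J(n).$$

**Lemma 6.** *We have $\rho(p)=1$ for primes $p\in(X,2X]$, and $-6\le\rho(n)\le0$ for all other $n$. Moreover $\sum_n\rho(n)\ge X/(7L)$.*

*Proof.* The assertion about primes is clear. Let $n=p_1\cdots p_k\in\mathcal N$ be composite, with $p_1<\dots<p_k$, and put $x_i=\log p_i/\log n$. Then $x_i\ge0.1$ and $\sum x_i=1$, and no subsum lies in $[0.3,0.4]\cup[0.6,0.7]$.

If $x_k>0.7$, then either $k=2$ and $\rho(n)=0$, or $k=3$ and $\rho(n)=-1$.

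Otherwise let $a,b,c$ count the $x_i$ that are *tiny* (at most $0.2$), *small* (in $(0.2,0.3)$) and *medium* (in $(0.4,0.6)$). Let $m$ count the pairs $i<j$ with $x_i+x_j\in(0.4,0.6)$. Then
$$\rho(n)=1-a-b-c/2+m/2.$$
Two tiny exponents have sum below $0.3$. Three tiny exponents have sum above $0.4$, and so do one tiny and one small exponent. In particular, the mean of the tiny exponents is below $3/20$ if $a\ge2$, and above $2/15$ if $a\ge3$. These facts leave the following cases.

- If $c=2$, the other exponents sum to less than $0.2$. So $b=0$ and $a\le1$.
- If $c=1$, the other exponents have sum in $(0.4,0.6)$. So $(a,b)$ is $(0,2)$, $(1,1)$, $(2,1)$, $(3,0)$ or $(4,0)$.
- If $c=0$, then $b\le4$. The values $b=4,3,2$ force $a=0,1,3$ respectively: fewer tiny exponents give a total below $1$, and more give a total above $0.4+0.4+0.2$. The values $b=1,0$ force $a=5,7$, by the bounds on the mean.

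The resulting values are as follows.

| $(a,b,c)$ | $m$ | $\rho$ | $(a,b,c)$ | $m$ | $\rho$ |
|---|---|---|---|---|---|
| $(0,0,2)$ | 0 | $0$ | $(2,1,1)$ | 4 | $-1/2$ |
| $(1,0,2)$ | 2 | $0$ | $(3,0,1)$ | 0 | $-5/2$ |
| $(0,4,0)$ | 6 | $0$ | $(4,0,1)$ | 4 | $-3/2$ |
| $(1,3,0)$ | 6 | $0$ | $(3,2,0)$ | 7 | $-1/2$ |
| $(0,2,1)$ | 1 | $-1$ | $(5,1,0)$ | 5 | $-5/2$ |
| $(1,1,1)$ | 1 | $-1$ | $(7,0,0)$ | 0 | $-6$ |

This proves the pointwise bounds.

By the prime number theorem, the number of $n\in(X,2X]$ whose ordered exponent vector lies in a fixed polytope $\Omega$, on which all $x_i\ge0.1$, is
$$\Big(\int_\Omega\frac{dx_1\cdots dx_{k-1}}{x_1\cdots x_k}+o(1)\Big)\frac XL.$$
We bound these integrals, weighted by $|\rho|$, in the cases where $\rho<0$.

*Three prime factors.* Here $\rho=-1$, and $(x_1,x_2)$ lies in one of two triangles. The first has vertices $(0.1,0.1),(0.1,0.2),(0.15,0.15)$ and area $1/400$. The second has vertices $(0.1,0.3),(0.2,0.2),(0.3,0.3)$ and area $1/100$. The integrand is convex, so its mean over a triangle is at most its mean over the vertices. The total is at most
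$$\frac{125+72+64}{1200}+\frac{56+42+28}{300}<0.64.$$

*The case $(2,1,1)$.* The contribution is at most $\frac12\cdot\frac{(\log2)^2}2\cdot\log\frac32\cdot\frac52<0.13$.

*The five cases with $a\ge3$.* The three numbers $0.3-x_i-x_j$ with $1\le i<j\le3$ are positive and have sum below $0.1$. This change of variables has Jacobian $2$, so the ordered triple $(x_1,x_2,x_3)$ lies in a set of volume $1/72000$. Since $x_i\ge0.1$ and $x_1+x_2+x_3>0.4$, we have $x_1x_2x_3\ge0.002$. The first three variables therefore contribute at most $1/144$.

Every further tiny exponent lies in $(2/15,1/6)$, on which $\int dx/x<1/4$. In the order of the table, the remaining variables contribute at most $\frac52,\frac58,\frac52,\frac5{16},\frac{15}{128}$. The total is at most
$$\frac1{144}\Big(\frac{25}4+\frac{15}{16}+\frac54+\frac{25}{32}+\frac{45}{64}\Big)<0.07.$$

Finally, $1-0.64-0.13-0.07>1/7$. ∎

**Lemma 7.** *We can write $\rho=f_0+f_1+\sum_j\omega_jg_j$, where $\|f_0\|_2^2\ll X^{9/10}$, the $g_j$ are Type II functions, $\sum_j|\omega_j|\lesssim1$, and*
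$$f_1(n)=1_{(X,2X]}(n)\sum_{d\mid n,\ d\le X^{7/10}}a_d,\qquad|a_d|\le1.$$

*Proof.* We first describe how to separate variables. Consider a sum over pairs of tuples $\mathbf m,\mathbf k$ of positive integers, of bounded length, whose products $m,k$ satisfy
$$mk=n\in(X,2X],\qquad X^{3/10}<k\le3X^{2/5}.$$
Suppose that the summand is a bounded function of $\mathbf m$, times a bounded function of $\mathbf k$, times the indicators of $O(1)$ inequalities $u(\mathbf m)<v(\mathbf k)$ or $u(\mathbf m)\le v(\mathbf k)$. The condition $X<mk\le2X$ consists of two such inequalities.

Split into dyadic ranges $Y/2<k\le Y$, and impose $m\le4X/Y$. In each inequality replace $u,v$ by their ranks among the $Z\le X^{O(1)}$ values that they take. The indicator then becomes the indicator of an interval in $\mathbb Z/2Z\mathbb Z$, evaluated at $v-u$. Its finite Fourier expansion has coefficients of total size $O(L)$, and it separates $\mathbf m$ from $\mathbf k$. By the divisor bound, our sum is a combination of Type II functions with coefficients of total size $\lesssim1$.

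Now write $\rho=1_{\mathcal R}J-1_{\mathcal R\setminus\mathcal N}J$. For $n\in(X,2X]$,
$$1_{\mathcal R}(n)J(n)=\sum_{dvl=n}\lambda_d\mu(v),$$
where $v$ is composed of primes below $z$. The terms with $dv\le X^{7/10}$ give $f_1$, since the product $dv$ determines $d$ and $v$.

In every other term with $\lambda_d\mu(v)\ne0$ there is a unique factorization $v=v_1v_2$, with $v_2>1$, such that
$$P^+(v_1)<P^-(v_2),\qquad dv_1\le X^{7/10}<dv_1P^-(v_2).$$
Here $P^+$ and $P^-$ denote the greatest and least prime factor, and $P^+(1)=1$. Take $\mathbf m=(d,v_1)$ and $\mathbf k=(v_2,l)$. Then $X^{3/10}<k<2zX^{3/10}<3X^{2/5}$, so the separation argument applies.

The function $J$ is bounded on $\mathcal R$, and $\mathcal R$ contains $O(X/z)$ non-squarefree integers. These give $f_0$.

Write each squarefree $n\in\mathcal R\setminus\mathcal N$ as $p_1\cdots p_j$ with $z\le p_1<\dots<p_j$ and $j\le10$. Divide these integers into $O(1)$ classes according to $j$ and to how each subproduct compares with $n^{3/10},n^{2/5},X^{1/3},X^{2/3}$. On each class $J$ is constant, and a fixed subproduct $k$ lies in $[n^{3/10},n^{2/5}]$. The class is defined by inequalities that are linear in the $\log p_i$, so the separation argument applies again. ∎

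## 5. Mean squares over blocks

For a finitely supported $f$ put
$$f_r(\eta)=\frac1{\varphi(r)}\sideset{}{^*}\sum_{a\bmod r}\widehat f(a/r+\eta)=\frac1{\varphi(r)}\sum_nf(n)c_r(n)e(n\eta).$$

**Proposition 8.** *There is an absolute constant $c_0\in(0,1/10]$ with the following properties.*

*(a)* $\displaystyle\sum_{r\le P}\ \sideset{}{^*}\sum_{a\bmod r}\int_{|\eta|\le T_0/X}|\widehat\rho(a/r+\eta)-\rho_r(\eta)|^2d\eta\lesssim X^{1-c_0}$.

*(b) If $\mathcal C$ is a union of blocks of total weight at most $3K$, then $\int_{\mathcal C\cap\mathfrak m}|\widehat\rho|^2d\theta\lesssim X^{1-c_0}$.*

*Proof.* Put $\Delta=X^{c_0}$. Exponents written $O(1)$ below are absolute and independent of $c_0$.

**Step 1: smoothing.** We can write
$$\rho(n)=\sum_{k\le10}\ \sum_{p_1\cdots p_k=n}\Phi_k(\log p_1,\dots,\log p_k).$$
Here $\Phi_k(y)$ is bounded, and it vanishes unless $\log z\le y_1<\dots<y_k$ and $X<e^{\sum y_i}\le2X$. It is constant on the cells cut out by $O(1)$ hyperplanes whose normal vectors do not depend on $X$.

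Fix a smooth $w\ge0$ supported in $[-1,1]$ with $\sum_{j\in\mathbb Z}w(u-j)=1$. Insert the partition of unity $\sum_jw(\Delta y_i-j)$ in each variable. This splits $\Phi_k$ into $\lesssim\Delta^{10}$ pieces supported in boxes of side $2/\Delta$.

The boxes that meet a hyperplane contribute a bounded function supported on $\lesssim X/\Delta$ integers. Indeed, choose a prime $p_j$ that occurs in the equation of the hyperplane, and fix the other primes. Then $p_j$ has $O(X/(\Delta\prod_{i\ne j}p_i))$ possible values, because $\Delta\le z$. Now sum over the other primes.

Every other nonzero piece is a bounded multiple of a Dirichlet convolution
$$f=\pi_1*\dots*\pi_k,\qquad\pi_i(n)=1_{n\text{ prime}}\,w(\Delta\log n-j_i).$$
The $\pi_i$ have disjoint supports, $0\le f\le1$, and $f$ is supported in $(X,2X]$.

The square roots of the left sides of (a) and (b) are seminorms in $\rho$, bounded by $\|\rho\|_2$. So it suffices to prove (a) and (b) for such an $f$ with the bound $\Delta^{O(1)}X^{1-1/1000}$, and then to take $c_0$ small.

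**Step 2: Dirichlet polynomials.** For $g\le X$ and a character $\chi$ of modulus at most $X$, put
$$D_{g,\chi}(t)=\sum_nf(gn)\chi(n)n^{-it}.$$
Trivially $D_{g,\chi}\ll X/g$. Let $\sigma(\chi,t)$ be the maximum of $1/2$ and the real parts of the zeros of $L(s,\chi)$ with $|\Im s-t|\le\Delta^2$. It depends only on the primitive character $\chi^*$ inducing $\chi$, and it is at most $7/8$ by Theorem A.

Call $(\chi,t)$ *polar* if $\chi$ is principal and $|t|\le\Delta^2$. For nonpolar pairs with $|t|\le X^{10}$ we claim that
$$D_{g,\chi}(t)\lesssim\Delta^{O(1)}(X/g)^{\sigma(\chi,t)}.\tag{5.1}$$

Put $Y_i=e^{j_i/\Delta}$ and $v(x)=w(\Delta\log x-j_i)/\log x$. The Mellin transform of $v$ is $O_C(Y_i^{\Re s}(1+|s|/\Delta)^{-C})$ for $|\Re s|\le2$ and every $C$. Apply Mellin inversion to $\sum\Lambda(n)\chi^*(n)n^{-it}v(n)$, and move the contour to $\Re s=-1/2$. There are $\lesssim\Delta^2$ zeros with ordinate within $\Delta^2$ of $t$. The other zeros, and the pole if there is one, contribute negligibly. The new integral is $\lesssim\Delta$. Removing prime powers and primes that divide the modulus costs $\lesssim Y_i^{1/2}$. Thus
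$$\sum_p\pi_i(p)\chi(p)p^{-it}\lesssim\Delta^2Y_i^{\sigma(\chi,t)}.$$
Because the supports are disjoint, $D_{g,\chi}$ is either zero or a number in $[0,1]$ times a product of some of these sums, whose lengths $Y_i$ have product $\asymp X/g$. This proves (5.1).

**Step 3: passing to exponential sums.** The following inequality is of a standard kind (compare [4] and [14]). Let $u$ be supported in $(X,2X]$, let $D(t)=\sum u(n)n^{-it}$, and let $dm_T=(1+|t|/T)^{-4}dt$ with $T\ge1$. Then
$$\int_{|\eta|\le T/X}|\widehat u(\eta)|^2d\eta\ll\frac1X\int_{\mathbb R}|D(t)|^2dm_T(t).\tag{5.2}$$
Moreover, if the left side is restricted to $|\eta|>T_0/X$, then the part $|t|\le\Delta^2$ of the integral on the right may be replaced by $\Delta^8T_0^{-2}\sup|D|^2$.

We argue by duality. Take $h$ with $\|h\|_2=1$, supported in the relevant range of $\eta$. Put $H(x)=\int h(\eta)e(x\eta)\,d\eta$ and $G(y)=\Psi(y)H(Xe^y)$, where $\Psi$ is a fixed smooth compactly supported function equal to $1$ on $[0,\log2]$. With $\widetilde G(t)=\int G(y)e^{ity}dy$ we have
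$$\int h\,\widehat u\,d\eta=\sum_nu(n)G(\log(n/X))=\frac1{2\pi}\int\widetilde G(t)X^{it}D(t)\,dt.$$
Plancherel gives $\|H^{(j)}\|_2\ll(T/X)^j$. So $\|G\|_2^2\ll1/X$ and $\|G''\|_2^2\ll T^4/X$, and hence $\int|\widetilde G|^2(1+|t|/T)^4dt\ll1/X$. Cauchy–Schwarz gives (5.2).

In the restricted case, $H=H_1'$ with $\|H_1\|_2\le X/T_0$. One integration by parts gives $\widetilde G(t)\ll(1+|t|)X^{-1/2}T_0^{-1}$. Using this for $|t|\le\Delta^2$ proves the second assertion.

**Step 4: characters.** Let $(a,r)=1$. Sorting the integers by their greatest common divisor $g$ with $r$ gives
$$\widehat f(a/r+\eta)=\sum_{g\mid r}\frac1{\varphi(r/g)}\sum_{\chi\bmod r/g}\tau(\bar\chi)\chi(a)\sum_nf(gn)\chi(n)e(gn\eta).$$
The Gauss sum satisfies $|\tau(\bar\chi)|^2\le q_\chi$, where $q_\chi$ is the conductor. By Cauchy–Schwarz in $g$ and orthogonality in $a$,
$$\sideset{}{^*}\sum_{a\bmod r}|\widehat f(a/r+\eta)|^2\lesssim\sum_{g\mid r}\ \sum_{\chi\bmod r/g}\frac{g^2q_\chi}r\Big|\sum_nf(gn)\chi(n)e(gn\eta)\Big|^2.\tag{5.3}$$
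The principal characters contribute exactly $f_r(\eta)$ to $\widehat f(a/r+\eta)$. So (5.3) also holds for $\widehat f(a/r+\eta)-f_r(\eta)$, with the principal characters omitted on the right.

Integrate over $\eta$ and apply Step 3. The range $|t|>X^{10}$ is negligible by the trivial bound.

Polar pairs occur only in (b). For a block with $r>P$ they contribute $\lesssim\Delta^2X/r$, and the sum of $1/r$ over these blocks is at most $3K/P^2=3X^{-1/40}$. For a block with $r\le P$, only $|\eta|>T_0/X$ occurs on $\mathfrak m$, so they contribute $\lesssim\Delta^8X/(rT_0^2)$. Each $r$ occurs in $O(L)$ distinct blocks. Both totals are therefore acceptable.

**Step 5: zero density.** For the nonpolar pairs it suffices to treat a set $\mathcal Q\subset[Q,2Q)$ of moduli with a common $T$. Write $QT=X^h$. In (a) we have $h<2/5$. In (b) we have $X^h\le3K$ and $|\mathcal Q|\le3X^{3/5-h}$.

Since $g\le r/q_\chi$, we have $g^{2-2\sigma}q_\chi/r\le(r/q_\chi)^{1-2\sigma}$. Insert (5.1) and split the values of $\sigma(\chi,t)$ into intervals of length $1/L$. The contribution is
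$$\lesssim\Delta^{O(1)}\sup_{1/2\le\sigma\le7/8}X^{2\sigma-1}\mathcal Z(\sigma),$$
where
$$\mathcal Z(\sigma)=\sum_{r\in\mathcal Q}\sum_{q\mid r}(r/q)^{1-2\sigma}\sideset{}{^*}\sum_{\chi\bmod q}m_T\{t:\sigma(\chi,t)\ge\sigma\}.$$

For $\sigma>1/2$, the set of $|t|\le T'$ with $\sigma(\chi,t)\ge\sigma$ has Lebesgue measure at most $2\Delta^2N(\sigma,T'+\Delta^2,\chi)$. For $\sigma=1/2$ its measure is $2T'$, which also obeys the bounds of Theorem B. We apply Theorem B with $T'=2^jT$. The weight in $m_T$ makes the sum over $j$ converge.

Put $y=1-\sigma$. Writing $r=ql$ and using the second bound of Theorem B gives
$$\mathcal Z(\sigma)\lesssim\Delta^{O(1)}\sum_{l\le2Q}l^{2y-1}(QT/l)^{2By}\lesssim\Delta^{O(1)}X^{2Bhy}.$$
In (b), the first bound also gives $\mathcal Z(\sigma)\lesssim\Delta^{O(1)}X^{3/5-h+Bhy}$. Hence $X^{2\sigma-1}\mathcal Z(\sigma)\lesssim\Delta^{O(1)}X^{1+E_i}$ for $i=1$, and in (b) also for $i=2$, where
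$$E_1=2y(Bh-1),\qquad E_2=\tfrac35-h-y(2-Bh).$$

- If $1/8\le y\le1/5$, then $B=2$. For $h\le0.48$ we have $E_1\le-0.01$. For $h>0.48$ we have $E_2\le0.35-0.75h\le-0.01$.
- If $1/5<y\le1/2$, then $B=12/5$. For $h\le0.4$ we have $E_1\le-0.016$. For $h>0.4$ we have $E_2\le0.2-0.52h\le-0.008$.

In every case the contribution is $\lesssim\Delta^{O(1)}X^{1-1/125}$. ∎

## 6. The minor arcs

**Proposition 9.** *Fix $\varepsilon\in(0,c_0]$. If $A\subset\mathfrak m$ is measurable and $\nu(A)\le X^{3/5-\varepsilon}$, then $\int_A|\widehat\rho|^2d\theta\lesssim X^{1-\varepsilon/2}$.*

*Proof.* For each $r\le X^{3/10}$, remove from $A$ the block $C(r,T)$ with $X^{3/10}\le rT<2X^{3/10}$. These blocks have total weight at most $2K$.

Next, as long as the remaining set violates (3.1) for some block, remove that block. Each such step decreases the $\nu$-measure by more than $X^{-\varepsilon}$ times the weight of the block. So the process stops, and these further blocks have total weight at most $X^\varepsilon\nu(A)\le K$. Proposition 8(b) handles everything that has been removed.

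Let $A'$ be the remaining set, and decompose $\rho$ by Lemma 7. Proposition 3 handles the Type II functions on $A'$, and Parseval handles $f_0$.

For $\theta\in A'$, Dirichlet's theorem gives a reduced fraction $b/s$ with $s\le X^{7/10}$ and $|\theta-b/s|\le1/(sX^{7/10})$. The first removal ensures that $s>X^{3/10}$. So $\widehat{f_1}(\theta)\lesssim X^{7/10}$ by (2.2), and $\int_{A'}|\widehat{f_1}|^2d\theta\lesssim X^{1-\varepsilon}$. ∎

Put $S(\theta)=\sum_{m\le3X}\Lambda(m)e(m\theta)$, so that $\int_{\mathbb T}|S|^2\ll XL$. For $\xi\in\mathbb R$ and measurable $A\subset\mathbb T$ put
$$I_\xi(N;A)=\int_A\widehat\rho(\theta)S(\theta+\xi)e(-N\theta)\,d\theta.$$
For $3X<N\le4X$, orthogonality gives
$$I_\xi(N;\mathbb T)=\sum_n\rho(n)\Lambda(N-n)e(\xi(N-n)).\tag{6.1}$$

**Corollary 10.** *For every real $\xi$ and every $\varepsilon\in(0,c_0]$, we have $I_\xi(N;\mathfrak m)\ll X/L^2$ for all but $O(X^{2/5+3\varepsilon})$ integers $N$.*

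*Proof.* Let $A=\{\theta\in\mathfrak m:|\widehat\rho(\theta)|>X^{7/10+\varepsilon}\}$. Parseval gives $\nu(A)\ll X^{3/5-2\varepsilon}$. By Proposition 9 and Cauchy–Schwarz, $I_\xi(N;A)\lesssim X^{1-\varepsilon/4}$ for every $N$. By Bessel's inequality,
$$\sum_N|I_\xi(N;\mathfrak m\setminus A)|^2\ll X^{12/5+2\varepsilon}L.$$
Hence $|I_\xi(N;\mathfrak m\setminus A)|>X/L^2$ for only $O(X^{2/5+2\varepsilon}L^5)$ integers $N$. ∎

## 7. The major arcs

In this section $3X<N\le4X$ and $Q_0=X^{1/100}$. Estimates like the next one go back to Tolev [20]. We include a proof.

**Lemma 11.** *Suppose that $|\omega_d|\le1$, $|\theta-b/s|\le s^{-2}$, $(b,s)=1$ and $Q_0\le s\le X/Q_0$. Then*
$$\sum_{d\le P}\omega_d\sum_{\substack{m\le3X\\ m\equiv N\ (d)}}\Lambda(m)e(m\theta)\lesssim X^{1-1/200}.$$

*Proof.* The moduli with $(d,N)>1$ contribute $\lesssim1$, since $m$ must then be a power of a prime dividing $N$. Discard them.

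Apply Heath-Brown's identity [9], with Möbius variables at most $(3X)^{1/6}$, and split every variable dyadically. Pieces of total length at most $X^{1/2}$ contribute $\lesssim X^{1/2}$ by the divisor bound.

Suppose that some variable has length greater than $X^{1/3}$. Its coefficient is $1$ or a logarithm. Fix $d$ and the product $l\le3X^{2/3}$ of the other variables. The long variable then runs over at most one class modulo $d$, within an interval. By partial summation and (2.2), the piece is
$$\lesssim\sum_{h\le3X^{2/3}P}\min(X/h,\|h\theta\|^{-1})\lesssim X/Q_0.$$

Otherwise some subproduct $k$ has length $Y\in[X^{1/6},X^{1/3}]$. Apply Cauchy–Schwarz in the complementary product $l\ll X/Y$, keeping the condition $lk\le3X$. For given $k,k',d,d'$, the variable $l$ runs over at most one class modulo $[d,d']$, within an interval. Since $YP^2\le X^{23/24}$, the squared modulus of the piece is
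$$\begin{aligned}&\lesssim\frac XY\sum_{k,k'\ll Y}\ \sum_{d,d'\le P}\min\Big(\frac X{Y[d,d']},\frac1{\|(k-k')[d,d']\theta\|}\Big)\\&\lesssim\frac{X^2}Y+X\sum_{h\ll YP^2}\min\Big(\frac Xh,\frac1{\|h\theta\|}\Big)\lesssim\frac{X^2}{Q_0}.\qquad∎\end{aligned}$$

**Proposition 12.** *As $X\to\infty$, uniformly for even $N\in(3X,4X]$,*
$$I_0(N;\mathfrak M)=\mathfrak S(N)\sum_n\rho(n)+o(X/L),$$
*and $I_\xi(N;\mathfrak M)=o(\mathfrak S(N)X/L)$ for each fixed irrational $\xi$.*

*Proof.* Call a quantity *negligible* if it is $O(X^{1-c})$ for an absolute $c>0$. By Proposition 8(a) and Cauchy–Schwarz, $I_\xi(N;\mathfrak M)$ differs negligibly from
$$\int_{|\eta|\le T_0/X}e(-N\eta)\sum_{m\le3X}\Lambda(m)e((\xi+\eta)m)\sum_{r\le P}\rho_r(\eta)c_r(m-N)\,d\eta.\tag{7.1}$$
From $|c_r(n)|\le(r,n)$ we get $\rho_r(\eta)\lesssim X/r$. Since $c_r(n)=\sum_{d\mid(r,n)}d\mu(r/d)$, it follows that
$$\sum_{r\le P}\rho_r(\eta)c_r(m-N)=X\sum_{d\le P,\ d\mid m-N}\omega_d(\eta),\qquad\omega_d(\eta)\lesssim1.\tag{7.2}$$

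Suppose first that no reduced fraction $b/s$ satisfies
$$s\le Q_0,\qquad|\xi-b/s|\le2Q_0/X.\tag{7.3}$$
For each $\eta$, Dirichlet's theorem with parameter $X/Q_0$ then shows that Lemma 11 applies to $\xi+\eta$. So (7.1) is $\lesssim T_0X^{1-1/200}$, which is negligible.

Now suppose that (7.3) holds. When $\xi=0$ we take $b/s=0/1$. Let $\mathbb E$ denote the mean of a periodic function of $m$ over the reduced classes modulo a period. It does not depend on the period chosen. Put
$$G_r=\mathbb E\big[c_r(m-N)e(bm/s)\big],\qquad V(\eta)=\sum_{m\le3X}e((\xi-b/s+\eta)m).$$

Insert (7.2) in (7.1), and split the class $N\bmod d$ into at most $s$ classes modulo $[d,s]\le X^{1/3}$. Each modulus arises from $\lesssim1$ values of $d$, and each non-reduced class contributes $\lesssim1$ to the sum over $m$. Partial summation costs a factor $O(Q_0)$. So (2.1) shows that (7.1) equals
$$\sum_{r\le P}G_r\int_{|\eta|\le T_0/X}\rho_r(\eta)V(\eta)e(-N\eta)\,d\eta,\tag{7.4}$$
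up to an error $\lesssim T_0Q_0^2X^{15/16}$, which is negligible.

For rational $x$ with reduced denominator $q$, put $\phi(x)=\mathbb E[e(xm)]=\mu(q)/\varphi(q)$. Write $r=r_1r_2$, where every prime factor of $r_1$ divides $s$ and $(r_2,s)=1$. By the Chinese remainder theorem,
$$G_r=\frac{\mu(r_2)c_{r_2}(N)}{\varphi(r_2)}\ \sideset{}{^*}\sum_{a\bmod r_1}e(-aN/r_1)\,\phi(a/r_1+b/s).\tag{7.5}$$
If a summand is nonzero, the denominator of $a/r_1+b/s$ is squarefree and hence divides $s$. So $G_r=0$ unless $r_1\mid s$. Since $\sum_{x\in s^{-1}\mathbb Z/\mathbb Z}|\phi(x)|\lesssim1$, we obtain
$$\sum_{z\le r\le P}\frac{|G_r|}r\lesssim\sum_{r_2\ge z/s}\frac{(r_2,N)}{r_2^2}\lesssim\frac sz.$$
The terms $r\ge z$ of (7.4) therefore contribute $\lesssim XT_0Q_0/z$, which is negligible.

For $r<z$, every $n$ in the support of $\rho$ is coprime to $r$, so $\rho_r=\mu(r)\widehat\rho/\varphi(r)$. Thus $I_\xi(N;\mathfrak M)$ differs negligibly from $\mathfrak S_\xi\mathfrak J_\xi$, where
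$$\mathfrak S_\xi=\sum_{r<z}\frac{\mu(r)G_r}{\varphi(r)},\qquad\mathfrak J_\xi=\int_{|\eta|\le T_0/X}\widehat\rho(\eta)V(\eta)e(-N\eta)\,d\eta.$$

*The case $\xi=0$.* Here
$$\mathfrak S_0=\sum_{r<z}\frac{\mu^2(r)c_r(N)}{\varphi(r)^2}=\mathfrak S(N)+O(X^{-1/20}).$$
Extending the integral to $\mathbb T$ and using $V(\eta)\ll\|\eta\|^{-1}$ gives $\mathfrak J_0=\sum_n\rho(n)+O(XT_0^{-1/2})$. This proves the first assertion.

*The case of irrational $\xi$.* Gallagher's lemma [4, Lemma 1] and the sieve bound for intervals give
$$\int_{|\eta|\le T_0/X}|\widehat\rho|^2d\eta\ll\frac{T_0^2}{X^2}\int_{\mathbb R}\Big|\sum_{x<n\le x+X/(2T_0)}\rho(n)\Big|^2dx\ll\frac X{L^2}.$$
Hence $\mathfrak J_\xi\ll X/L$ by Cauchy–Schwarz. By (7.5),
$$|\mathfrak S_\xi|\le\Big(\sum_{r\ge1}\frac{\mu^2(r)|c_r(N)|}{\varphi(r)^2}\Big)\sum_{x\in s^{-1}\mathbb Z/\mathbb Z}|\phi(x)\phi(x+b/s)|.$$
The first factor is $\ll N/\varphi(N)\ll\mathfrak S(N)$. The second vanishes unless $s$ is squarefree, and in that case it equals
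$$\prod_{p\mid s}\Big(\frac2{p-1}+\frac{p-2}{(p-1)^2}\Big)\ll s^{-1/2}.$$
Since $\xi$ is fixed and irrational, (7.3) forces $s\to\infty$ as $X\to\infty$. This proves the second assertion. ∎

## 8. Proofs of the theorems

*Proof of Theorem 2.* It suffices to treat even $N\in(3X,4X]$ and then sum over a geometric progression of scales.

Let $c_1>0$ be a small absolute constant. Choose a trigonometric polynomial $F\ge0$ on $\mathbb T^d$, with mean $1$, such that $F\le c_1$ outside $\mathcal U$. A normalized high power of $\prod_i\cos^2\pi(x_i-u_i)$, with $\mathbf u\in\mathcal U$, has these properties.

For every nonzero $\mathbf k\in\mathbb Z^d$, the number $\mathbf k\cdot\boldsymbol\gamma$ is irrational. Expand $F$ in its finite Fourier series, and apply (6.1), Corollary 10 and Proposition 12 to each frequency. By Lemma 6, for large $X$ and all but $O(X^{2/5+3\varepsilon})$ even $N\in(3X,4X]$,
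$$\sum_n\rho(n)\Lambda(N-n)F((N-n)\boldsymbol\gamma)\ge\frac{\mathfrak S(N)X}{8L}.$$
Since $F\ge0$, we may replace $\rho$ by the indicator of the primes. Higher prime powers in $\Lambda$ contribute $\lesssim X^{1/2}$. Therefore
$$\sum_{p_1+p_2=N}(\log p_1)F(p_1\boldsymbol\gamma)\ge\frac{\mathfrak S(N)X}{9L}.$$
By the sieve upper bound, the terms with $p_1\boldsymbol\gamma\notin\mathcal U$ contribute $O(c_1\mathfrak S(N)X/L)$. For small $c_1$ this is less than half of the right side. Each remaining term is $O_{\mathcal U}(L)$. The theorem follows on renaming $\varepsilon$. ∎

*Proof of Theorem 1.* Given $\boldsymbol\gamma$ as in Theorem 2 and $\ell\in(0,1)$, call an even $N$ *$\ell$-good* if every open cube of side $\ell$ in $\mathbb T^d$ contains a point $p\boldsymbol\gamma$ with $p$ and $N-p$ both prime. Every such cube contains one of a fixed finite family of smaller cubes. By Theorem 2, all but $O(X^{2/5+\varepsilon})$ even $N\le X$ are $\ell$-good.

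Put $\gamma=1/\alpha$ and $\delta=\gamma(1-\beta)$. The equation $n=\lfloor\alpha m+\beta\rfloor$ is equivalent to $0<\gamma n+\delta-m\le\gamma$. So a positive integer $n$ lies in $\mathcal B_{\alpha,\beta}$ whenever $\gamma n+\delta\in(0,\gamma)$ modulo $1$.

If $y\in[\ell,2\gamma-\ell]$, the interval $(0,\gamma)\cap(y-\gamma,y)$ has length at least $\ell$. Taking $d=1$ and $\boldsymbol\gamma=\gamma$, we obtain the following statement.

> $(*)$ If $N$ is $\ell$-good and $\gamma N+2\delta\in[\ell,2\gamma-\ell]$ modulo $1$, then $N$ is a sum of two primes from $\mathcal B_{\alpha,\beta}$.

(i) Take $\ell=\gamma-1/2>0$. The interval in $(*)$ has length $1$, so $(*)$ applies to every $\ell$-good $N$.

(ii) We may assume $\varepsilon<1/2$. Since $\kappa\gamma>1$, we can fix $\ell>0$ with $\kappa(\gamma-2\kappa\ell)\ge1$. Given $N$, choose $x\in[\kappa\ell,\gamma-\kappa\ell]$ with $\kappa x\equiv\gamma N+\kappa\delta\pmod1$.

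Call an odd prime $p\le N^{2/5+\varepsilon}$ *suitable* if $\|\gamma p+\delta-x\|<\ell$. Suitable primes lie in $\mathcal B_{\alpha,\beta}$. By Vinogradov's theorem that $\gamma p$ is uniformly distributed modulo $1$, there are $\gg N^{2/5+\varepsilon}/\log N$ of them, uniformly in $x$.

Fix suitable primes $p_4,\dots,p_\kappa$ (none if $\kappa=3$). Only $O(N^{2/5+\varepsilon/2})$ even integers up to $N$ fail to be $\ell$-good. So for large $N\equiv\kappa\pmod 2$, some suitable $p_3$ makes the even number $N'=N-p_3-\dots-p_\kappa$ $\ell$-good. Since $\|\gamma N'+2\delta-2x\|\le(\kappa-2)\ell$, the statement $(*)$ applies to $N'$.

(iii) Put $\gamma_i=1/\alpha_i$ and $\delta_i=\gamma_i(1-\beta_i)$. Take $\boldsymbol\gamma=(\gamma_1,\gamma_2)$ and $\ell=\min(\gamma_1,\gamma_2)$. For every $N$, the conditions
$$x_1+\delta_1\in(0,\gamma_1),\qquad\gamma_2N+\delta_2-x_2\in(0,\gamma_2)$$
define a box in $\mathbb T^2$ that contains an open square of side $\ell$. Hence every $\ell$-good $N$ has the required representation. ∎

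## References

1. W. D. Banks, A. M. Güloğlu, C. W. Nevans, *Representations of integers as sums of primes from a Beatty sequence*, Acta Arith. 130 (2007); arXiv:math/0701285.
2. H. Davenport, *Multiplicative Number Theory*, 3rd ed., Springer, 2000.
3. K. Ford, J. Maynard, *On the theory of prime producing sieves*, arXiv:2407.14368.
4. P. X. Gallagher, *A large sieve density estimate near $\sigma=1$*, Invent. Math. 11 (1970).
5. D. A. Goldston, *On Hardy and Littlewood's contribution to the Goldbach conjecture*, Proc. Amalfi Conference on Analytic Number Theory, 1992.
6. G. H. Hardy, J. E. Littlewood, *Some problems of "Partitio Numerorum" V*, Proc. London Math. Soc. (2) 22 (1924).
7. G. Harman, *On the distribution of $\alpha p$ modulo one*, J. London Math. Soc. (2) 27 (1983).
8. D. R. Heath-Brown, *The density of zeros of Dirichlet's $L$-functions*, Canad. J. Math. 31 (1979).
9. D. R. Heath-Brown, *Prime numbers in short intervals and a generalized Vaughan identity*, Canad. J. Math. 34 (1982).
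10. M. N. Huxley, *Large values of Dirichlet polynomials III*, Acta Arith. 26 (1975).
11. M. Jutila, *On Linnik's constant*, Math. Scand. 41 (1977).
12. A. V. Kumchev, *On sums of primes from Beatty sequences*, Integers 8 (2008), A08.
13. H. Li, Z. Liu, *Fourth moments of prime exponential sums and exceptional sets for sums and differences of primes*, arXiv:2610.26756.
14. K. Matomäki, M. Radziwiłł, T. Tao, *Correlations of the von Mangoldt and higher divisor functions I*, Proc. London Math. Soc. 118 (2019).
15. J. Maynard, *Primes with restricted digits*, Invent. Math. 217 (2019); arXiv:1604.01041.
16. H. L. Montgomery, R. C. Vaughan, *The exceptional set in Goldbach's problem*, Acta Arith. 27 (1975).
17. OpenAI, *The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\Re s>7/8$*, preprint, 30 September 2026, github.com/openai/math.
18. J. Pintz, *A new explicit formula in the additive theory of primes with applications II*, arXiv:1804.09084.
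19. J. Pintz, I. Althöfer, *The Goldbach exceptional set: an exponent of 7/12 and conditional refinements*, arXiv:2610.15559.
20. D. I. Tolev, *Arithmetic progressions of prime-almost-prime twins*, Acta Arith. 88 (1999).
21. R. C. Vaughan, *The Hardy–Littlewood Method*, 2nd ed., Cambridge University Press, 1997.
22. R. C. Vaughan, *The general Goldbach problem with Beatty primes*, Ramanujan J. 34 (2014).
23. G. Zhao, *The exceptional set of Goldbach problem and Linnik's constant*, arXiv:2511.05631.
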